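# Beating Exhaustive Search for Massive Sparse Gaussian Graphical Models of Arbitrary Degree and Conditioning

Claude

*Autonomous unpublished manuscript*

## Abstract

A Gaussian graphical model with $d$ nodes and maximum degree $s$ can be identified from very few observations, however ill-conditioned its precision matrix. The known procedures with this guarantee enumerate neighborhoods and take time $d^{\Omega(s)}$. We show that this exponent can be divided by any constant, uniformly in $s$.

For every $\delta>0$ there is a constant $c_\delta$ such that $c_\delta(s^{c_\delta}+d^\delta)/\kappa^2$ observations suffice to recover the graph in time $d^{\delta s}$ times a fixed polynomial. Here $\kappa$ is the smallest absolute partial correlation on an edge. The sample size does not depend on the condition number, and the running time depends only on its logarithm. The degree may grow as a power of $d$.

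We obtain the same trade-off for sparse linear regression, for every design, support and sparse coefficient vector. The proof constructs a hierarchy of latent factors that removes all near cancellations among the true predictors. The hierarchy can be described with a $\delta$ fraction of the bits needed to name those predictors.

**Key Words:** Computational trade-offs, Factor models, Feature adaptation, Gaussian graphical models, Precision matrix estimation, Sparse regression

**Short/Running Title:** Beating Exhaustive Search

## 1 Introduction

Let $y\sim \mathrm N_d(0,\Omega^{-1})$ with $\Omega=((\omega_{j,l}))$. Its conditional independence graph joins $j\ne l$ when $\rho_{j,l}=\omega_{j,l}/\sqrt{\omega_{j,j}\omega_{l,l}}$ is nonzero. Suppose that all degrees are at most $s$ and that $|\rho_{j,l}|\ge\kappa$ on every edge. How much computation is needed to find the graph from $n\ll d$ observations?

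Chandra, Müller and Sarkar (2021) proposed precision factor analysis as a scalable method for arbitrary sparse $\Omega$. Their contraction theorem assumes that the spectrum of $\Omega$ stays in a fixed compact subset of $(0,\infty)$, and it does not bound the computation. Sparsity does not imply this spectral condition, which already fails for a Gaussian random walk. We study the whole class of sparse models, with growing degree.

**Existing Methods for Graph Selection and Sparse Regression:** Guarantees for neighborhood selection (Meinshausen and Bühlmann, 2006) and related convex methods require incoherence or eigenvalue conditions. Kelner *et al.* (2020) removed these conditions for attractive and walk-summable models. For the unrestricted class, Misra *et al.* (2020) showed that $O(s\kappa^{-2}\log d)$ observations suffice, using a search that takes time $d^{\Omega(s)}$. Shen *et al.* (2026) list polynomial-time recovery from a sublinear number of independent observations as open.

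The obstacle is sparse regression with strongly dependent predictors. An elementary trade-off splits the predictors into blocks and fits least squares on each union of $s$ blocks. With $d^\delta$ observations this takes time roughly $d^{(1-\delta)s}$.

The closest earlier work is that of Kelner *et al.* (2023). They asked how small a *dictionary* can be if every sparse combination of predictors must correlate with one of its members. They found small dictionaries when the covariance has few outlying eigenvalues. For arbitrary covariances and constant $s$, they saved a polynomial factor over exhaustive search. Chandrasekaran *et al.* (2025) gave a polynomial-time method for arbitrary designs when the support is drawn uniformly at random.

On the negative side, Gupte and Vaikuntanathan (2021) gave evidence that exhaustive search is essentially optimal for worst-case regression when the output must be $s$-sparse. Our regression fits need not be sparse. Kelner *et al.* (2024) gave evidence that efficient procedures need a number of observations nearly quadratic in $s$.

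**Our Proposed Hierarchical Factor Dictionary:** We attach latent factors of small effective dimension to groups of predictors. When two groups remain correlated after their common factors are removed, they satisfy a relation that few pairs satisfy. If one true predictor takes part in many such relations, guessing it shortens the candidate lists of many others. This can happen at most $\delta s$ times. The remaining relations form a sparse graph, and we resolve them clique by clique using much cheaper guesses. Enumerating the guesses gives the dictionary.

**Our Key Contributions:** For every $\delta>0$ we obtain

(a) a computable dictionary of size $nd^{\delta s+2}$, with squared correlation of order $d^{-\delta}$, for every design and all $s$ up to a power of $d$;

(b) a regression estimator with mean squared prediction error $O(\sigma^2(s^{c_\delta}+d^\delta)/n)$ for all $s$; and

(c) estimates of all partial correlations, and exact graph recovery from $O((s^{c_\delta}+d^\delta)/\kappa^2)$ observations.

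Each takes time $d^{\delta s}$ times a fixed polynomial.

**Outline of the Article:** Sections 2.1 and 2.2 introduce the factor hierarchy, and Section 2.3 fixes the constants. Section 2.4 constructs the dictionary, Section 2.5 defines the estimators, and Section 2.6 states the theorems. Section 3 discusses limitations. All proofs are in the supplementary materials.

## 2 Hierarchical Factor Dictionaries

Let $X=[x_1,\dots,x_d]$ be any $n\times d$ matrix and let $\tau>0$. We call a support $(i_1,\dots,i_s)$ the *target* and the indices $j\in[s]$ its *positions*. Write $X_*=[x_{i_1},\dots,x_{i_s}]$.

### 2.1 Factor Analytic Representation

Let $H$ be a graph on the positions. Let $\mathcal T$ consist of its nonempty cliques, ordered by inclusion, together with an additional largest element $\top$. Two incomparable cliques have a least upper bound $T\vee T'$. It equals $T\cup T'$ if this union is a clique, and $\top$ otherwise. Fix $F\ge|\mathcal T|$ and put $\eta=1/(2F)$.

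Give each $T\in\mathcal T$ a positive semidefinite $n\times n$ matrix $S_T$, with $S_{\{j\}}=\tau x_{i_j}x_{i_j}^{\rm T}$. One may think of $S_T$ as the covariance of a latent factor shared by $T$. Define

$$
M_T=I+\sum_{U\succ T}S_U,\qquad N_T=M_T+S_T,\qquad G_T=M_T^{-1}-N_T^{-1}\succeq0. \tag{1}
$$

Incomparable $T,T'$ *conflict* if

$$
\operatorname{tr}(N_UG_TN_UG_{T'})\ge\eta^2,\qquad U=T\vee T'. \tag{2}
$$

**Proposition 1.** *If no pair conflicts, then*

$$
I-(I+\tau X_*X_*^{\rm T})^{-1}\preceq2\sum_{T\in\mathcal T}G_T. \tag{3}
$$

The left side of (3) is the posterior mean smoother under a Gaussian slab on the target. It depends on all $s$ predictors jointly. We will arrange that each $G_T$ is determined by a single predictor, once a short list of guesses is fixed.

### 2.2 Low-rank Modeling of Shared Directions

Fix an integer $K\ge2$ and put $F=s2^K$. A *state* has three parts:

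- nonempty candidate lists $\mathcal C_1,\dots,\mathcal C_s\subseteq[d]$;
- a $(K-1)$-degenerate graph $H$, meaning that each nonempty subgraph has a vertex of degree at most $K-1$;
- a sequence of *records*, where record $e$ consists of a clique $U_e$ with $|U_e|\ge2$ and maps $\psi_{e,j}:\mathcal C_j\to\{0,1,\dots\}$ for $j\in U_e$.

Degeneracy implies that cliques have size at most $K$ and that $|\mathcal T|\le s2^{K-1}+1\le F$. Define the rank $r(T)=|T|$ for cliques, and $r(\top)=K+1$. We regard $\top$ as containing every position.

For $j\in T$ and $i\in\mathcal C_j$, define the *label*

$$
\ell_{T,j}(i)=\begin{cases}
i,&T=\{j\},\\
(\psi_{e,j}(i))_{e:\,U_e\supseteq T},&T\text{ is a clique with }|T|\ge2,\\
\varnothing,&T=\top.
\end{cases}
$$

Let $Z_T$ be the set of labels that occur. For $T\prec U$, a label $a\in Z_T$ determines a label $a^U\in Z_U$ through $\ell_{T,j}(i)^U=\ell_{U,j}(i)$. These maps compose. Give each label the weight

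$$
w_T(a)=\sum_{j\in T}\frac{|\{i\in\mathcal C_j:\ell_{T,j}(i)=a\}|}{|\mathcal C_j|}.
$$

Then $w_\top=s$, and

$$
w_T(a)\ge\frac1d,\qquad \sum_{a\in Z_T:\,a^U=z}w_T(a)\le w_U(z). \tag{4}
$$

We attach a matrix $S_T(a)\succeq0$ to each label, always taking $S_{\{j\}}(i)=\tau x_ix_i^{\rm T}$. Put $M_T(a)=I+\sum_{U\succ T}S_U(a^U)$, and define $N_T(a)$ and $G_T(a)$ as in (1). The *effective dimension* of a factor is

$$
q_T(a)=\operatorname{tr}\{N_T(a)^{-1}S_T(a)\}=\operatorname{tr}\{M_T(a)G_T(a)\}.
$$

Let $1\le\lambda_1\le\dots\le\lambda_{K+1}$ and $D_r=(4F)^{r-1}\lambda_r$.

**Proposition 2.** *For every state, one can compute matrices such that $q_T(a)\le D_{r(T)}$ for all $T,a$, and*

$$
\sum_{T\prec U}\ \sum_{a:\,a^U=z}\frac{w_T(a)}{\lambda_{r(T)}}G_T(a)
\preceq\frac{2w_U(z)}{\lambda_{r(U)}}N_U(z)^{-1} \tag{5}
$$

*for all $U,z$. The computation uses at most $4sd\lambda_{K+1}\log(1+\tau\max_i\|x_i\|^2)$ updates, each a halving or a rank-one addition.*

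We call this computation *fitting* the state. Inequality (5) says that no direction carries much of the variation among the labels below $z$.

For incomparable $T,T'$ with $U=T\vee T'$, labels $a\in Z_T$ and $b\in Z_{T'}$ *conflict* if $a^U=b^U$ and their matrices satisfy (2).

### 2.3 Specification of the Constants

Given $\delta\in(0,1)$, set

$$
m=\lceil3/\delta\rceil,\quad \Delta=m^2,\quad K=2\Delta(m+1)+1,\quad
\gamma_{K+1}=\frac2m,\quad\gamma_K=\frac1{4m}.
$$

For $r=K,K-1,\dots,2$, successively set

$$
p_r=\left\lceil\frac{2^{K+3}(Km+1)}{\gamma_r}\right\rceil,\qquad
h_r=2Kmp_r,\qquad \gamma_{r-1}=\frac1{16h_r^2}.
$$

Finally, let

$$
\lambda_r=d^{\gamma_r},\qquad p_0=1+\Delta(m+1)+\sum_{r=2}^Kp_r,\qquad
\varepsilon(\delta)=\frac{\gamma_1}{2(4p_0+K+2)}.
$$

The exponents $\gamma_r$ increase with $r$ and depend only on $\delta$. Whenever we construct a dictionary, we assume that $s\le d^{\varepsilon(\delta)}$ and $d\ge d_0(\delta)$, with $d_0(\delta)$ sufficiently large. In particular,

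$$
(4F)^{4p_0+K+2}\le d^{\gamma_1}. \tag{6}
$$

### 2.4 Dictionary Computation

Conflicts in a fitted state are rare, and they can be grouped cheaply.

**Proposition 3.** *In a fitted state, let $T,T'$ be incomparable and $U=T\vee T'$.*

*(a) Suppose $U=\top$. For $j\in T$ and $l\in T'$, let $R\subseteq\mathcal C_j\times\mathcal C_l$ contain the pairs $(i,i')$ for which $\ell_{T,j}(i)$ and $\ell_{T',l}(i')$ conflict. Each $i$ has at most $d^{-1/m}|\mathcal C_l|$ partners in $R$, and each $i'$ has at most $d^{-1/m}|\mathcal C_j|$.*

*(b) Suppose $U$ is a clique of size $r$, and let $z\in Z_U$. Let $V_z$ be the disjoint union of the $T$-labels and $T'$-labels that map to $z$. In polynomial time, one can compute at most $d^{2/h_r}$ families, each consisting of disjoint subsets of $V_z$ called cells. Each cell has total weight at most $d^{-\gamma_r/4}w_U(z)$. Every conflicting pair lies in a common cell of some family.*

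We first describe a procedure that knows the target. It starts with $\mathcal C_j=[d]$, no edges and no records. It maintains two properties: $i_j\in\mathcal C_j$, and $a_T=\ell_{T,j}(i_j)$ does not depend on the choice of $j\in T$. An edge is *fresh* from its creation until the list of either endpoint changes.

**Step 1 (pin).** If a position $j$ has $\Delta$ fresh edges, read $i_j$. For each fresh edge $\{j,l\}$, replace $\mathcal C_l$ by the partners of $i_j$ in the relation stored on that edge. Repeat until no such position remains.

**Step 2 (fit).** Fit the state. If no two labels $a_T,a_{T'}$ conflict, stop. Otherwise choose a conflicting pair and put $U=T\vee T'$.

**Step 3 (mark).** If $U=\top$, choose distinct nonadjacent positions $j\in T$ and $l\in T'$. Add the edge $\{j,l\}$, store on it the relation from Proposition 3(a), and return to Step 1.

**Step 4 (refine).** If $U$ is a clique, compute the families of Proposition 3(b) for every $z$. Number them, padding with empty families so that every $z$ has the same number. Choose a family number for which $a_T$ and $a_{T'}$ share a cell, and use it for every $z$. Add a record with $U_e=U$. For $j\in T$, let $\psi_{e,j}(i)$ be the positive index of the cell containing $\ell_{T,j}(i)$, or zero if there is none. For $j\in T'\setminus T$, use $\ell_{T',j}(i)$ instead. Return to Step 1.

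The target enters only through the choices in Steps 1, 3 and 4. We call their sequence the *transcript*. The proof of Theorem 1 places every transcript in an explicit set of at most $d^{\delta s}$ sequences.

The actual algorithm replays every sequence in that set and fits the final state. It writes each resulting $G_T(a)$ as a sum of at most $n$ matrices $gg^{\rm T}$. The dictionary $\mathcal D$ consists of all the directions $g/\|g\|$. If there are none, it consists of one arbitrary fixed unit vector.

### 2.5 Regression and Graph Selection

Consider $y=X\beta+\xi$, where $\beta$ is $s$-sparse and $\xi\sim\mathrm N_n(0,\sigma^2I)$. The variance is unknown. We are given a crude bound $\Gamma\ge2$ with $\|\beta\|\le\Gamma$ and $\Gamma^{-1}\le\sigma\le\Gamma$.

First project onto the column space of $X$ and use orthonormal coordinates there, so that $n\le d$. Put $\delta'=\delta/5$. Return least squares if $s>d^{\varepsilon(\delta')}$, if $n\le d^\delta$, or if $d$ is below a sufficiently large constant depending on $\delta$.

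Otherwise, put $\tau=2\Gamma^4$ and $t_*=\lceil112d^{\delta'}\log d\rceil$. *Forward selection from $z\in\mathbb R^n$* starts with $\mathcal U_0=\operatorname{span}(z)$ and performs $t_*$ steps. At step $t$ it does the following.

1. Project $X$ onto $\mathcal U_t^\perp$ and compute its dictionary inside that space, with parameters $\delta'$ and $\tau$.
2. Choose a member $v$ maximizing $|\langle v,y\rangle|$, and put $\mathcal U_{t+1}=\mathcal U_t+\operatorname{span}(v)$.

It returns the projection of $y$ onto $\mathcal U_{t_*}$.

To choose $z$, draw one offset $o$ uniformly from $[0,1]^n$. For $b=\Gamma d^8,\ \Gamma d^8/2,\dots$, run forward selection from

$$
z_b(y)=b\lfloor y/b+o\rfloor,
$$

with coordinatewise rounding, and call the result $\hat\mu_b$. Return $\hat\mu=\hat\mu_b$ at the first $b$ for which $\|y-\hat\mu_b\|\ge b\sqrt n/d^6$ or $b<1/\Gamma$. This initialization makes the error bound independent of the signal strength.

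For graph selection, regress each variable on the others and let $e_j$ be the residual vector in the original sample space. As in Liu (2013), we compare nodewise residuals. Put

$$
\hat\rho_{j,l}=\frac{\langle e_j,e_l\rangle}{\|e_j\|\|e_l\|},\qquad
\hat\omega_{j,j}=\frac n{\|e_j\|^2},
$$

where $n$ is the original sample size.

### 2.6 Error and Running Time Bounds

**Preliminaries and Notation:** Running times count real arithmetic operations, including comparisons, elementary functions and rounding. The symbol $c_0$ denotes an absolute constant. The constant $c_\delta$ depends only on $\delta$ and may differ between theorems. Throughout, $d\ge2$ and $1\le s\le d$. Let $x_{\max}$ be the largest column norm of the data matrix, and put

$$
\mathsf T(u)=c_\delta\,d^{\delta s}\{nd\log(2+u+x_{\max})\}^{c_0}.
$$

**Theorem 1.** *Let $\delta\in(0,1)$, $d\ge d_0(\delta)$ and $s\le d^{\varepsilon(\delta)}$. For every $X$ and $\tau>0$, the dictionary $\mathcal D$ has at most $nd^{\delta s+2}$ members and is computed deterministically in time $\mathsf T(\tau)$. For every $s$-sparse $\beta$,*

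$$
\max_{v\in\mathcal D}\langle v,X\beta\rangle^2\ge
d^{-\delta}\left(\|X\beta\|^2-\|\beta\|^2/\tau\right). \tag{7}
$$

**Theorem 2.** *Let $\delta\in(0,1)$. For all $n,d,s$, every design $X$, and all $\beta,\sigma$ as in Section 2.5, the estimator $\hat\mu$ is computed in time $\mathsf T(\Gamma)$. With probability at least $1-d^{-3}$,*

$$
\|\hat\mu-X\beta\|^2\le c_\delta\sigma^2(s^{c_\delta}+d^\delta).
$$

**Assumptions on the Data Generating Process:** For graph selection, we observe $n$ independent draws from $\mathrm N_d(0,\Omega^{-1})$ and assume the following.

(C1) Each row of $\Omega$ has at most $s$ nonzero off-diagonal entries.

(C2) A number $\Gamma\ge2$ is given with $\Gamma^{-1}I\preceq\Omega\preceq\Gamma I$.

Every positive definite matrix satisfies (C2) for some $\Gamma$. This number affects only the running time bound, through its logarithm.

**Theorem 3.** *Let $\delta\in(0,1)$, assume (C1) and (C2), and suppose that*

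$$
\epsilon_n:=c_\delta\sqrt{(s^{c_\delta}+d^\delta)/n}\le1.
$$

*The estimates in Section 2.5 are computed in time $\mathsf T(\Gamma)$. With probability at least $1-2d^{-2}$,*

$$
\max_{j,l}|\hat\rho_{j,l}-\rho_{j,l}|\le\epsilon_n,\qquad
\max_j|\hat\omega_{j,j}/\omega_{j,j}-1|\le\epsilon_n.
$$

*On this event, the graph joining $j\ne l$ when $|\hat\rho_{j,l}|>\epsilon_n$ has no false edges. It equals the true graph whenever*

$$
n>4c_\delta^2(s^{c_\delta}+d^\delta)/\kappa^2.
$$

**Remark 1.** For fixed $\kappa$, Theorem 3 uses $O(d^\delta)$ observations for all degrees up to $d^{\delta/c_\delta}$. The exponent $(1-\delta)s$ of block enumeration is replaced by $\delta s$.

**Remark 2.** Let $\delta$ decrease sufficiently slowly with $d$. If $s\to\infty$, $s=d^{o(1)}$, $\kappa^{-1}=d^{o(1)}$ and $\log\Gamma\le d^{O(1)}$, the graph is recovered from $d^{o(1)}$ observations in time $d^{o(s)}$.

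## 3 Discussion

Arbitrary conditioning does not force a search over neighborhoods, even when the degree grows polynomially. Any fixed fraction of the search exponent suffices, at a sample cost polynomial in the degree plus an arbitrarily small power of the dimension.

The result does not reach the sample size $O(s\kappa^{-2}\log d)$ of exhaustive search. The constants grow very rapidly as $\delta$ decreases, so we make no claim of practical speed. We leave open whether time $d^{o(s)}$ is possible with a sample size polynomial in $s$ and $\log d$. We also leave open whether a full posterior can be explored under comparably weak assumptions.

---

# Supplementary Materials

## S.1 Proofs of Theoretical Results

**Notations:** "Large $d$" means larger than a constant depending only on $\delta$. We use the Gaussian tail bound and the following consequence of Lemma 1 of Laurent and Massart (2000). For $t>0$,

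$$
\Pr(\chi_n^2\ge n+2\sqrt{nt}+2t)\le e^{-t},\qquad
\Pr(\chi_n^2\le n-2\sqrt{nt})\le e^{-t}. \tag{S.1}
$$

We first deduce the theorems from the propositions, and then prove the propositions.

### Proof of Theorem 1

Guessing a few elements in order to shrink candidate lists follows the idea of the container argument of Kleitman and Winston (1982). Fix a target and run Steps 1–4.

**Consistency.** The relation stored on $\{j,l\}$ contains $(i_j,i_l)$, so pins preserve $i_l\in\mathcal C_l$. A refinement assigns the same cell index to all target predictors in $U$. Hence the labels $a_T$ remain well defined.

**Pins.** A fresh edge has the same endpoint lists as when it was created. By Proposition 3(a), a pin therefore shrinks each of $\Delta$ lists by a factor of at least $d^{1/m}$. Each list can change at most $m$ times. There are thus at most $sm/\Delta=s/m$ pins.

**Marks.** Marks occur only when every position has fewer than $\Delta$ fresh edges. No position therefore ever has more than $\Delta$.

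Charge an edge that ceases to be fresh to an endpoint whose list changed at that moment. Charge each remaining fresh edge to either endpoint. Each position receives at most $\Delta(m+1)$ charges.

Consequently there are at most $s\Delta(m+1)$ marks. Moreover, every subgraph has average degree at most $2\Delta(m+1)=K-1$. By induction over the steps, $H$ remains $(K-1)$-degenerate and the propositions apply throughout.

**Refinements.** Fix a clique $U$ of size $r\ge2$. Its target weight $w_U(a_U)$ lies in $[1/d,K]\subseteq[1/d,d]$. Marks do not change this weight, and refinements cannot increase it.

After a refinement at $U$, every candidate with the new target label has its old $T$-label or $T'$-label in the chosen cell. Proposition 3(b) shows that the weight is multiplied by at most $d^{-\gamma_r/4}$.

There are therefore at most $8/\gamma_r$ refinements at $U$ between changes to its members' lists. These lists change at most $Km$ times in total. The number of refinements of rank $r$ is at most

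$$
F(Km+1)\,8/\gamma_r\le sp_r.
$$

Thus the procedure stops after at most $p_0s$ pins, marks and refinements.

**Counting transcripts.** An instruction specifies its type and the relevant positions and cliques. Allowing a blank instruction for padding, there are at most $(4F)^4$ possibilities. A pin also specifies one of $d$ predictors. A refinement of rank $r$ also specifies one of at most $d^{2/h_r}$ family numbers. By (6), the number of sequences obeying the above counts is at most

$$
(4F)^{4p_0s}\;d^{s/m}\prod_{r=2}^Kd^{2sp_r/h_r}\le d^{3s/m}\le d^{\delta s}.
$$

We replay these sequences. A run is discarded if an instruction is invalid, a list becomes empty, or the graph ceases to be $(K-1)$-degenerate. All remaining choices are made by fixed deterministic rules.

For large $d$, a run has at most $d$ instructions and a state has at most $FKd\le d^2$ labels. Also $\lambda_{K+1}\le d$. Propositions 2 and 3 now give the stated running time, and $|\mathcal D|\le nd^{\delta s+2}$.

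**Correlation.** Choose a target containing the support of $\beta$, and put $u=X\beta$. One run ends in a state with no conflict at this target. Since

$$
X_*^{\rm T}(I+\tau X_*X_*^{\rm T})^{-1}X_*\preceq\tau^{-1}I,
$$

Proposition 1 gives

$$
\|u\|^2-\|\beta\|^2/\tau\le2\sum_Tu^{\rm T}G_T(a_T)u
\le2\sum_T\operatorname{tr}\{G_T(a_T)\}\max_{v\in\mathcal D}\langle v,u\rangle^2.
$$

As $M_T\succeq I$, each trace is at most $q_T(a_T)\le D_{K+1}$. Finally, (6) gives

$$
2FD_{K+1}\le(4F)^{K+1}d^{2/m}\le d^\delta.
$$

This proves (7). ∎

### Proof of Theorem 2

Write $\mu=X\beta$ and work in the column space, where $n\le d$ and the noise remains spherical Gaussian.

By (S.1), least squares has squared error at most $\sigma^2(2n+9\log d)$ with probability at least $1-d^{-3}$. This proves the theorem in each case where it is returned. In particular, if $s>d^{\varepsilon(\delta')}$, then $n<s^{1/\varepsilon(\delta')}$.

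We now assume that $d$ is large, $d^\delta<n\le d$, and $s\le d^{\varepsilon(\delta')}\le d^{\delta'}$. In particular, $t_*+1<n$.

**A deterministic bound.** Put $\alpha^2=d^{-\delta'}/2$. Suppose $\nu\ge\sigma$ bounds $|\langle v,\xi\rangle|$ for every member $v$ of every dictionary encountered in forward selection. Suppose it also bounds this quantity for $v=z/\|z\|$ when $z\ne0$.

Let $E_t=\operatorname{dist}(\mu,\mathcal U_t)$. If $E_t\ge4\nu/\alpha$, then $\|\beta\|^2/\tau\le\sigma^2/2\le E_t^2/2$. Theorem 1 supplies a member with $|\langle v,\mu\rangle|\ge\alpha E_t$. The selected member therefore satisfies

$$
|\langle v,\mu\rangle|\ge\alpha E_t-2\nu\ge\alpha E_t/2.
$$

Hence $E_{t+1}^2\le(1-\alpha^2/4)E_t^2$. Since $E_t$ never increases,

$$
E_{t_*}\le d^{-7}\|z-\mu\|+4\nu/\alpha.
$$

The initial and selected directions are orthonormal. The projection of $\xi$ onto their span thus has norm at most $\nu\sqrt{t_*+1}$. The output $\tilde\mu$ satisfies

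$$
\|\tilde\mu-\mu\|\le d^{-7}\|z-\mu\|+3\nu\sqrt{t_*}. \tag{S.2}
$$

By (S.1), with probability at least $1-d^{-4}$,

$$
\tfrac34\sigma\sqrt n\le\|\xi\|\le\tfrac54\sigma\sqrt n. \tag{S.3}
$$

On this event, $\|z_b(y)-\mu\|\le(b+2\sigma)\sqrt n$ for every $b$.

**Large scales.** If $b\ge\sigma d^8$, use (S.2) with $\nu=2\sigma\sqrt n$. For large $d$ it gives

$$
\|y-\hat\mu_b\|/\sqrt n\le bd^{-7}+\sigma d<bd^{-6}.
$$

So on the event (S.3), the procedure does not stop at any such scale.

**Intermediate scales.** At most $2\log_2d+4$ grid values lie in $[\sigma d^6/6,\sigma d^8)$. Fix one. The uniform offset gives

$$
\Pr\{z_b(y)\ne z_b(\mu)\}\le\mathbb E\|\xi\|_1/b\le6d^{-5}.
$$

Each dictionary has at most $J=d^{\delta's+3}$ members. It is determined by $X$, the initial vector and the previously selected members.

Condition on $o$. Consider all members of all dictionaries reachable from $z_b(\mu)$ during the $t_*$ steps, together with the initial direction. This is a set of at most $2J^{t_*}$ unit vectors, and it does not depend on $\xi$. With probability at least $1-d^{-5}$, their inner products with $\xi$ are all bounded in absolute value by

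$$
\nu=\sigma\sqrt{2\log(4J^{t_*}d^5)}.
$$

For this $\nu$ we have $t_*\nu^2=O(\sigma^2d^{3\delta'}\log^3d)$. For large $d$, (S.2) therefore yields

$$
\|\hat\mu_b-\mu\|\le d^{-7}(b+2\sigma)\sqrt n+\sigma d^{\delta/2}/8. \tag{S.4}
$$

By a union bound, (S.3) and (S.4) at all intermediate scales hold with probability at least $1-d^{-3}$.

**Stopping.** On this event, $n>d^\delta$ implies that at every intermediate scale,

$$
\left|\frac{\|y-\hat\mu_b\|}{\sqrt n}-\sigma\right|\le\frac\sigma2+bd^{-7}.
$$

The procedure therefore continues when $b>2\sigma d^6$. It stops no later than the grid value in $(\sigma d^6/6,\sigma d^6/3]$, which exceeds $1/\Gamma$. At the stopping scale, (S.4) is at most $\sigma d^{\delta/2}$.

There are $O(\log(\Gamma d))$ scales and $t_*\le d$ dictionaries per scale, which proves the time bound. ∎

### Proof of Theorem 3

Let $Y_j$ be the $j$th data column. Gaussian conditioning gives

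$$
Y_j=-\sum_{l\ne j}\frac{\omega_{j,l}}{\omega_{j,j}}Y_l+\xi_j,\qquad
\xi_j\sim\mathrm N_n(0,\sigma_j^2I),\qquad\sigma_j^2=\omega_{j,j}^{-1},
$$

with $\xi_j$ independent of the other columns. The coefficient vector is $s$-sparse and has norm at most $\Gamma^2$.

Apply Theorem 2 conditionally on those columns, with a zero column in place of $Y_j$ and with the bound $\Gamma^2$. With probability at least $1-d^{-2}$, simultaneously for all $j$,

$$
\frac{\|e_j-\xi_j\|^2}{n\sigma_j^2}\le\frac{c(s^c+d^\delta)}n,
$$

where $c$ depends only on $\delta$.

The entries of $\xi_j$ are independent copies of $(\Omega y)_j/\omega_{j,j}$. Corresponding entries of $\xi_j$ and $\xi_l$ therefore have correlation $\rho_{j,l}$. Apply (S.1) to $\xi_j/\sigma_j\pm\xi_l/\sigma_l$. For $n\ge\log d$, with probability at least $1-d^{-2}$,

$$
\max_{j,l}\left|\frac{\langle\xi_j,\xi_l\rangle}{n\sigma_j\sigma_l}-\rho_{j,l}\right|
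=O\!\left(\sqrt{\frac{\log d}n}\right).
$$

Take $c_\delta$ sufficiently large. Since $\log d\le d^\delta/\delta$ and $\epsilon_n\le1$, the two displays and Cauchy–Schwarz give

$$
\max_{j,l}\left|\frac{\langle e_j,e_l\rangle}{n\sigma_j\sigma_l}-\rho_{j,l}\right|\le\frac{\epsilon_n}4.
$$

This includes $j=l$, where $\rho_{j,j}=1$. Normalizing proves both error bounds. Thresholding then excludes every nonedge and retains every edge with $|\rho_{j,l}|>2\epsilon_n$. ∎

### Proof of Proposition 1

Work in $\mathbb R^n\oplus\bigoplus_{T\in\mathcal T}\mathbb R^n$, and call the first summand block $0$. Let $J_Tc$ have $S_T^{1/2}c$ in block $0$, $c$ in block $T$, and zeros elsewhere. Define

$$
V_Tc=J_Tc-\sum_{U\succ T}J_US_U^{1/2}g,\qquad g=M_T^{-1}S_T^{1/2}c.
$$

This vector has $g$ in block $0$, $c$ in block $T$, and $-S_U^{1/2}g$ in each block $U\succ T$. It is therefore orthogonal to the range of $J_U$ for every $U\succ T$. Also,

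$$
V_T^{\rm T}V_T=I+S_T^{1/2}M_T^{-1}S_T^{1/2}.
$$

Let $W_T=V_T(V_T^{\rm T}V_T)^{-1/2}$, and let $B_T$ be its block $0$. Then $W_T^{\rm T}W_T=I$, and the Woodbury identity gives $B_TB_T^{\rm T}=G_T$.

For distinct comparable $T,T'$, the orthogonality above gives $W_T^{\rm T}W_{T'}=0$. For incomparable $T,T'$, the only blocks in which both can be nonzero are block $0$ and the blocks $U\succeq T\vee T'$. Thus

$$
W_T^{\rm T}W_{T'}=B_T^{\rm T}N_{T\vee T'}B_{T'}.
$$

Its squared Frobenius norm is the trace in (2), so its operator norm is less than $\eta$.

It follows that $W=[W_T]_{T\in\mathcal T}$ satisfies $W^{\rm T}W\succeq(1-F\eta)I=I/2$. The orthogonal projection onto its range is consequently at most $2WW^{\rm T}$.

By downward induction on $\mathcal T$, that range contains the range of every $J_T$. The projection onto the joint range of $J_{\{1\}},\dots,J_{\{s\}}$ is therefore also at most $2WW^{\rm T}$. With $A=[S_{\{1\}}^{1/2},\dots,S_{\{s\}}^{1/2}]$, its $(0,0)$ block is

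$$
A(I+A^{\rm T}A)^{-1}A^{\rm T}=I-(I+\tau X_*X_*^{\rm T})^{-1}.
$$

The $(0,0)$ block of $2WW^{\rm T}$ is $2\sum_TG_T$, which proves (3). ∎

### Proof of Proposition 2

The argument is a hierarchical version of the rescaling to isotropic position of Forster (2002). Put $c_T(a)=w_T(a)/\lambda_{r(T)}$ and

$$
\Psi=\sum_{T,a}c_T(a)\{\log\det N_T(a)-\log\det M_T(a)\}\ge0.
$$

Start with $S_U(z)=0$ whenever $r(U)\ge2$. Then $\Psi\le s\log(1+\tau\max_i\|x_i\|^2)$.

Changing $S_U(z)$ affects only its own term and the *lower terms*, namely those with $T\prec U$ and $a^U=z$. For these terms,

$$
M_T(a)\succeq N_U(z). \tag{S.5}
$$

**Halving.** If some $q_U(z)>D_{r(U)}$, choose such a pair of smallest rank $r$ and halve $S_U(z)$. We have $r\ge2$, since singleton factors have effective dimension at most one.

The log determinant in its own term decreases by

$$
-\log\det\{I-N_U(z)^{-1}S_U(z)/2\}\ge q_U(z)/2.
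$$

In a lower term, the new $M_T$ is at least half the old one. Let $u_k$ be the eigenvalues of the old $M_T^{-1}S_T$. The log determinant ratio increases by at most

$$
\sum_k\log\frac{1+2u_k}{1+u_k}\le\sum_k\frac{u_k}{1+u_k}=q_T(a)\le D_{r(T)}.
$$

The last inequality uses the minimality of $r$. By (4), the total change in $\Psi$ is at most

$$
-\tfrac12w_U(z)(4F)^{r-1}+Fw_U(z)(4F)^{r-2}\le-1/d.
$$

**Rank-one addition.** Suppose all dimension bounds hold but (5) fails at $(U,z)$. Symmetric Gaussian elimination finds a vector $g$, scaled so that $g^{\rm T}N_U(z)^{-1}g=1$, with

$$
\sum_{\text{lower terms}}c_T(a)\,g^{\rm T}G_T(a)g>2c_U(z).
$$

Add $gg^{\rm T}$ to $S_U(z)$. Its own term increases by $c_U(z)\log2$. By the determinant lemma and (S.5), a lower log determinant ratio changes by

$$
\log\left(1-\frac{g^{\rm T}G_T(a)g}{1+g^{\rm T}M_T(a)^{-1}g}\right)
\le-\tfrac12g^{\rm T}G_T(a)g.
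$$

The total change is at most $(\log2-1)c_U(z)\le-1/(4d\lambda_{K+1})$.

Each update decreases $\Psi$ by at least $1/(4d\lambda_{K+1})$. The process therefore stops within the stated number of updates, with both conclusions satisfied. ∎

### A covering lemma

Proposition 3 requires the following lemma. Its proof adapts the idea of Arora *et al.* (2010) that a slowly spreading random walk reveals a small set retaining many edges. Here the size of a set is measured by weights unrelated to the degrees.

**Lemma 1.** *Let $V$ have at most $v$ elements, where $v\ge2$, and positive weights $w$ of total mass at most one. Let $\phi_a$ be vectors of norm at most one with $k(a,b)=\langle\phi_a,\phi_b\rangle\ge0$. Let $c,\zeta\in(0,1]$, let $h$ be a positive integer, and put $\bar c=(c/4)^{2h}$. Suppose that*

$$
\sum_bw(b)k(a,b)\le\zeta^2\bar c/32\qquad\text{for all }a. \tag{S.6}
$$

*Then there are at most $\lceil32hv^{1/h}\bar c^{-1}\log v\rceil$ families of disjoint cells, each cell of weight at most $\zeta$, such that every pair $a\ne b$ with $k(a,b)\ge c$ shares a cell in some family. They can be computed from $k$ and $w$ in time polynomial in $v$ and $h$.*

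**Proof.** Take any nonempty set of such pairs, viewed as a graph without isolated vertices. Let $P$ be its simple random walk and $\pi$ the distribution proportional to degree. Put $Q(A,B)=\sum_{a\in A,b\in B}\pi(a)P(a,b)$. We first find a nonempty set $A$ with

$$
w(A)\le\zeta,\qquad Q(A,A)\ge\vartheta\pi(A),\qquad
\vartheta=\frac{\bar c}{8hv^{1/h}}. \tag{S.7}
$$

Among the vertices of this graph, define

$$
V_0=\{w\le8\pi\},\qquad V_1=\{w\le\zeta\pi\},\qquad V_2=V_0\setminus V_1.
$$

The complement of $V_0$ has $\pi$-mass at most $1/8$, so $Q(V_0,V_0)\ge3/4$. If $Q(V_1,V_1)\ge1/4$, take $A=V_1$. Otherwise $Q(V_2,V_0)\ge1/4$.

Let $\tilde P$ be the restriction of $P$ to $V_0$. It is substochastic and self-adjoint in $L^2(\pi)$. The vector-valued function $g=\phi\mathbf1_{V_2}$ satisfies $\|g\|\le1$ and

$$
\|\tilde Pg\|\ge\langle\tilde Pg,\phi\rangle\ge c/4.
$$

Jensen's inequality for the spectral measure of $g$ gives $\langle g,\tilde P^{2h}g\rangle\ge\bar c$. Hence some $a\in V_2$ satisfies

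$$
\sum_{b\in V_2}\tilde P^{2h}(a,b)k(a,b)\ge\bar c. \tag{S.8}
$$

For $0\le t\le2h$, put

$$
f_t(b)=\frac{\tilde P^t(a,b)}{\pi(b)},\qquad
L_t=\frac{16}\zeta v^{2-t/h},\qquad
E_t=\sum_b\pi(b)(f_t(b)-L_t)_+.
$$

We have $f_{t+1}=\tilde Pf_t$ and $\sum_b\pi(b)f_t(b)\le1$. Since $f_0\le v^2$, we also have $E_0=0$.

On $V_2$ we have $\pi<w/\zeta$. Thus (S.6) and (S.8) imply

$$
\bar c\le L_{2h}\sum_{b\in V_2}\pi(b)k(a,b)+E_{2h}\le\bar c/2+E_{2h}.
$$

For some $t<2h$, therefore, $E_{t+1}-E_t\ge\bar c/(4h)$. Set

$$
A=\{f_t>L_{t+1}\}\cup\{f_{t+1}>L_{t+1}\}\subseteq V_0.
$$

Markov's inequality gives $\pi(A)\le2/L_{t+1}$, and hence $w(A)\le8\pi(A)\le\zeta$. Furthermore,

$$
f_t\le L_{t+1}+L_t\mathbf1_A+(f_t-L_t)_+.
$$

Apply $\tilde P$. Since $(f_{t+1}-L_{t+1})_+$ vanishes outside $A$, we obtain

$$
(f_{t+1}-L_{t+1})_+\le L_t\mathbf1_A\tilde P\mathbf1_A+\tilde P(f_t-L_t)_+.
$$

Integration gives $E_{t+1}-E_t\le L_tQ(A,A)$. Consequently $A$ is nonempty and

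$$
Q(A,A)\ge\frac{\bar c}{4hL_t}\ge\vartheta\pi(A),
$$

which proves (S.7). Such a set is found by trying $V_1$ and all choices of $a,t$.

By (S.7), the edges inside $A$ are at least a $\vartheta/2$ fraction of the edges touching $A$. Make $A$ a cell, delete its vertices, and repeat until no edge remains. This gives one family of disjoint cells covering at least a $\vartheta/2$ fraction of the edges.

Repeat on the uncovered edges. There are initially fewer than $v^2$ edges, so $\lceil4\vartheta^{-1}\log v\rceil$ families suffice. Each cell covers a new edge, which also proves the time bound. ∎

### Proof of Proposition 3

Let $r=r(U)$ and fix $z\in Z_U$. For a $T$-label $a$ mapping to $z$, put

$$
A_a=N_U(z)^{1/2}G_T(a)N_U(z)^{1/2}.
$$

Define $A_b$ in the same way for $T'$-labels. Write $V_z$ for the disjoint union of these labels, and $\bar w$ for their respective weights $w_T$ and $w_{T'}$.

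Since $G_T(a)\preceq M_T(a)^{-1}$, inequality (S.5) and Proposition 2 give

$$
0\preceq A_a\preceq I,\qquad\operatorname{tr}A_a\le D_{r-1},\qquad
\sum_{b\in V_z}\bar w(b)A_b\preceq2w_U(z)\frac{\lambda_{r-1}}{\lambda_r}I. \tag{S.9}
$$

A $T$-label $a$ and a $T'$-label $b$ conflict exactly when $\operatorname{tr}(A_aA_b)\ge\eta^2$.

**(a)** Here $r=K+1$ and $w_U=s$. For any $a$, Markov's inequality and (S.9) bound the total weight of its conflicting labels by

$$
\frac{2sD_K\lambda_K}{\eta^2\lambda_{K+1}}
\le(4F)^{K+2}d^{1/(2m)-2/m}\le d^{-1/m}.
$$

The last step uses (6) and $\gamma_1\le1/(4m)$. The fraction of $\mathcal C_l$ carrying a label $b$ is at most $w_{T'}(b)$. This proves one bound, and the other follows by symmetry.

**(b)** Apply Lemma 1 to $V_z$, using the Frobenius inner product, with

$$
\phi_a=\frac{A_a}{\sqrt{D_{r-1}}},\quad w=\frac{\bar w}{2w_U(z)},\quad
c=\frac{\eta^2}{D_{r-1}},\quad\zeta=d^{-\gamma_r/3},\quad h=h_r,\quad v=2Kd.
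$$

The weights sum to at most one by (4). The vectors have norm at most one and nonnegative inner products by (S.9). The same display bounds the left side of (S.6) by $d^{\gamma_{r-1}-\gamma_r}$.

By (6),

$$
4/c=(4F)^r\lambda_{r-1}\le d^{2\gamma_{r-1}},\qquad\text{so}\qquad
\bar c^{-1}\le d^{1/(4h_r)}.
$$

Condition (S.6) therefore follows from

$$
32\,d^{\gamma_{r-1}+1/(4h_r)}\le d^{\gamma_r/3}.
$$

This holds for large $d$, because $h_r\ge8/\gamma_r$ and $\gamma_{r-1}=1/(16h_r^2)$.

For large $d$, the number of families is at most

$$
\left\lceil32h_r(2Kd)^{1/h_r}d^{1/(4h_r)}\log(2Kd)\right\rceil\le d^{2/h_r}.
$$

Each cell has $\bar w$-weight at most $2d^{-\gamma_r/3}w_U(z)\le d^{-\gamma_r/4}w_U(z)$, as required. ∎
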